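# On the ground states of the spin-½ antiferromagnetic Heisenberg chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the spin-½ antiferromagnetic Heisenberg chain has exactly one infinite-volume ground state, and that the same holds for the XXZ chain with anisotropy $1/2\le\Delta\le1$. No invariance of the state is assumed. Equivalently, the centre of a long chain at zero temperature becomes independent of whatever is attached to its ends. The proof bounds the price of a boundary condition, as in the finite-volume approach to the Aizenman–Higuchi theorem of Coquille, Duminil-Copin, Ioffe and Velenik. It rests on a uniqueness criterion for reflection positive nearest-neighbour chains which requires no spectral gap.

## 1 Introduction

### 1.1 History of the problem

Consider a quantum spin chain with quasi-local algebra $\mathfrak A=\bigotimes_{x\in\mathbb Z}M_D(\mathbb C)$ and formal Hamiltonian $H=\sum_x h_x$, where $h_x$ is a fixed interaction $h$ acting on the sites $x,x+1$. A state $\omega$ on $\mathfrak A$ is a *ground state* if
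$$\omega(A^*[H,A])\ge0\qquad\text{for all local }A.\tag{1.1}$$
This is the zero-temperature counterpart of the DLR equation [BKR, BR]. To classify its solutions is to find every local behaviour that a boundary condition can produce.

The basic example is the spin-½ XXZ chain,
$$H_\Delta=\sum_x\big(\sigma^1_x\sigma^1_{x+1}+\sigma^2_x\sigma^2_{x+1}+\Delta\,\sigma^3_x\sigma^3_{x+1}\big),$$
which is the Heisenberg antiferromagnet when $\Delta=1$. Its energy per site is known from the Bethe ansatz [YY], and the Heisenberg chain of finite even length has a unique ground state [LM]. Neither fact determines the solutions of (1.1), because a boundary condition may create a defect that survives in the limit.

This does happen in the ferromagnetic regime $\Delta<-1$. There the complete list of ground states, obtained by Matsui [Ma1] and by Koma and Nachtergaele [KN], contains infinitely many kinks. For very large positive $\Delta$, Datta and Kennedy [DK] and Matsui [Ma2] showed that kinks are unstable. For $\Delta=0$, Araki and Matsui [AM] proved uniqueness using free fermions. For the Heisenberg chain, uniqueness has long been expected, and it is the hypothesis under which Affleck and Lieb [AL] proved the absence of a gap; see [Ta] for background. To our knowledge it has remained open, as it has for every $\Delta\ne0$ in $(-1,1]$.

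The closest results come from stochastic geometry. Aizenman and Nachtergaele [AN] related the Heisenberg chain to a continuum random-cluster model with $q=4$; see also [ADW]. Duminil-Copin, Li and Manolescu [DLM], building on [DST], proved that the transition of this model is continuous. This controls particular limits, such as that of open chains of even length. A general ground state, however, acts on a segment through a *complex* combination of boundary conditions, to which probabilistic comparison does not apply.

The classical analogue of the problem was solved by Aizenman [Ai] and Higuchi [Hi] for the planar Ising model. Coquille and Velenik [CV] gave a finite-volume proof, which Coquille, Duminil-Copin, Ioffe and Velenik [CDIV] extended to the Potts model. Their idea is that an arbitrary boundary condition can only pay a price of the order of the boundary. It can therefore afford only boundedly many defects in the bulk, and at a well-chosen intermediate scale it can be exchanged for a simple one. It then remains to show that the surviving defects cannot stay near the centre.

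We borrow the idea of bounding this price, but face two new difficulties. The chain is gapless, so that defects have no minimal energy and cannot be counted. Moreover, one cannot condition a quantum state on what it does at an intermediate scale.

### 1.2 Statement of the results

**Theorem 1.1.** *For $1/2\le\Delta\le1$, the chain $H_\Delta$ has exactly one ground state $\omega_\Delta$. In particular, the ground state of the spin-½ antiferromagnetic Heisenberg chain is unique.*

The set of ground states is a face of the state space, and it contains every zero-temperature limit point of thermal states [BR]. Together with [AL], this gives the following.

**Corollary 1.2.** *For $1/2\le\Delta\le1$, the state $\omega_\Delta$ is pure and invariant under translations and under all spin rotations preserving $H_\Delta$. It is the limit of the thermal states as the temperature tends to zero, and it has no spectral gap.*

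There is an equivalent finite-volume statement. A *boundary condition* for $[-n,n]$ consists of a finite-dimensional auxiliary system and an arbitrary self-adjoint operator $H'$ acting on this system and on the spins $\pm n$.

**Theorem 1.3.** *Let $1/2\le\Delta\le1$ and let $A$ be local. Then*
$$\lim_{n\to\infty}\ \sup\big|\langle\psi,A\psi\rangle-\omega_\Delta(A)\big|=0,$$
*where the supremum is over all boundary conditions and all normalized lowest eigenvectors $\psi$ of $H_{\Delta,[-n,n]}+H'$.*

Most of the proof is not specific to this model. Call a chain *reflection positive* if
$$h=u\otimes1+1\otimes u-\sum_\alpha T_\alpha\otimes\overline{T_\alpha},\tag{1.2}$$
where $u$ is real symmetric, the finitely many $T_\alpha$ are Hermitian, and the bar denotes entrywise complex conjugation. After a rotation of every second spin, this class contains the XXZ chains of any spin with $\Delta\ge0$.

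**Theorem 1.4.** *Consider a reflection positive chain. Suppose that exactly one translation invariant state minimizes the energy per site, and that this state is pure. Then it is the only ground state.*

The method also applies to the quantum $q$-state Potts chain. Here $D=q$, and (1.2) holds with $T_i=|i\rangle\langle i|$ and $u=-\frac{g}{2q}Y$, where all entries of $Y$ equal $1$. Its transition is at $g=1$.

**Theorem 1.5.** *The quantum Potts chain has a unique ground state if $g>1$, and also if $g=1$ and $q\le4$.*

Let us outline the argument. The random-cluster representation shows that a state of low energy density resembles a certain state $\omega_0$ at most places (Section 2). A ground state has bounded excess energy, so there are two distant windows, one on each side of the origin, in which it is very close to $\omega_0$. These windows play the role of the flower domains of [CDIV]. Between them we can erase any defect at almost no cost, so the defect carries no energy (Section 3). Finally, repeated reflections would turn a defect without energy into a positive density of defects, which is impossible (Sections 4 and 5). This last step replaces the analysis of interface fluctuations in [CDIV].

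### 1.3 Open problems

▸ *Other anisotropies.* We do not treat $-1<\Delta<1/2$. For $0<\Delta<1/2$, only the hypothesis of Theorem 1.4 is missing; the associated random-cluster model has $q<1$ and is not monotone. For $\Delta<0$, the form (1.2) is lost as well.

▸ *Several phases.* For $\Delta>1$ one expects only the two Néel states. A kink between them cannot be erased, and one would have to prove that it delocalizes.

▸ *Rate of convergence.* The error in Theorem 1.3 should be polynomially small. We do not obtain a rate.

### 1.4 Notations

We write $A_x$ for the translate of $A$ by $x$, and $\mathfrak A_V$ for the observables supported in a finite set $V$. For an interval $I=[a,b]$, set $I^+=[a-1,b+1]$ and $H_I=\sum_{a\le x<b}h_x$. Let $E(n)$ be the lowest eigenvalue of $H_{[1,n]}$. States on a finite interval are extended arbitrarily to $\mathfrak A$ when needed. The norm of the restriction of $\nu-\nu'$ to $\mathfrak A_V$ is denoted by $d_V(\nu,\nu')$.

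Given a state with reduced density matrices $\rho_V$, define on $\mathfrak A_V$ the positive semidefinite form
$$\langle X,Y\rangle_V=\operatorname{Tr}\big(\rho_V^{1/2}X^*\rho_V^{1/2}Y\big),\qquad\|X\|_V^2=\langle X,X\rangle_V\le\|X\|^2 .$$
By Lieb's concavity theorem [Li], $\|X\|_V^2$ is a concave function of $\rho_V$. Averaging $\rho_{V'}$ over unitary conjugations on $V'\setminus V$ therefore gives
$$\|X\|_{V'}\le\|X\|_V\qquad\text{for }V\subset V',\ X\in\mathfrak A_V.\tag{1.3}$$

## 2 From the spin chain to the random-cluster model

Conjugate $H_\Delta$ by $\sigma^3$ on the odd sites, divide by $2$ and subtract a constant. This gives the interaction
$$h=-\tfrac12\big(\sigma^1\otimes\sigma^1+\sigma^2\otimes\sigma^2\big)+\tfrac\Delta2\big(\sigma^3\otimes\sigma^3-1\big),\tag{2.1}$$
whose ground states are in bijection with those of $H_\Delta$. In a basis where $\sigma^1,\sigma^2$ are real and $\sigma^3$ is imaginary, (2.1) has the form (1.2) with $(T_\alpha)=(\sigma^1,\sigma^2,\sqrt\Delta\,\sigma^3)/\sqrt2$.

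### 2.1 Reformulation of the problem

**Definition 2.1.** A translation invariant state $\omega_0$ is a *stable phase* if, for every sequence of states with $\nu_n(H_{[1,n]})-E(n)=o(n)$ and every local $A$,
$$\frac1n\sum_{x=1}^n\big|\nu_n(A_x)-\omega_0(A)\big|\longrightarrow0 .\tag{2.2}$$

The same then holds along subsequences, since the missing terms can be filled in with lowest eigenvectors.

**Theorem 2.2.** *If a reflection positive chain has a stable phase $\omega_0$, then $\omega_0$ is its only ground state.*

**Proposition 2.3.** *The chain (2.1) with $1/2\le\Delta\le1$ has a stable phase. So do the Potts chains of Theorem 1.5.*

Theorem 2.2 is proved in Sections 3–5. We first deduce the results of the introduction.

*Proof of Theorems 1.1, 1.3, 1.4 and 1.5.* Theorems 1.1 and 1.5 are immediate.

A vector $\psi$ as in Theorem 1.3 satisfies (1.1) for all $A$ supported in $(-n,n)$. Every limit point of such states is thus a ground state, and Theorem 1.3 follows by compactness.

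For Theorem 1.4, let $\omega_0$ be the minimizer and let $\nu_n$ be as in Definition 2.1. Consider the empirical measure of the $n$ translates $A\mapsto\nu_n(A_x)$, $1\le x\le n$, on the compact space of states. The barycentre of any limit point is translation invariant, with energy $\lim E(n)/n$ per site. This is the least possible value, so the barycentre is $\omega_0$. Since $\omega_0$ is pure, the limit point is the Dirac mass at $\omega_0$. This proves (2.2), and Theorem 2.2 applies. ∎

### 2.2 The loop representation

We recall the representation of [TL, BKW, AN]. Write $\Delta=\cos\gamma$ and $w=2\Delta\in[1,2]$. In the eigenbasis of $\sigma^3$, let
$$U=\begin{pmatrix}0&e^{i\gamma/2}\\e^{-i\gamma/2}&0\end{pmatrix},$$
and let $e_x$ act on the sites $x,x+1$ with matrix elements $\langle ij|e_x|kl\rangle=U_{ij}U_{kl}$. One checks that $e_x=-h_x+\frac i2\sin\gamma\,(\sigma^3_x-\sigma^3_{x+1})$. Hence
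$$L:=\sum_{x=1}^{n-1}e_x=-H_{[1,n]}+\tfrac i2\sin\gamma\,(\sigma^3_1-\sigma^3_n).\tag{2.3}$$

Draw one vertical line for each site on the cylinder $[1,n]\times\mathbb R/t\mathbb Z$. A *bridge* is a pair (bond, time). At a bridge, the two adjacent lines are cut and joined by a cap below and a cup above. A finite set $\beta$ of bridges thus produces a number $N(\beta)$ of disjoint loops.

Expand $\operatorname{Tr}e^{tL}$ as an integral over $\beta$, with Lebesgue measure on the ordered times. The trace of the time-ordered product of the $e_x$ factorizes over the loops. Since $U^2=1$, zigzags can be straightened. A contractible loop therefore contributes $\operatorname{Tr}(UU^{\mathsf T})=w$, and a winding loop contributes $2$. There are at most $n$ winding loops.

If Pauli matrices are inserted at points of the lines, the trace still factorizes. Each factor is the trace of a $2\times2$ unitary matrix, and so has modulus at most $2$.

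Let $Q=\int w^{N(\beta)}\,d\beta$ and $\mathbb P=Q^{-1}w^{N(\beta)}d\beta$. The Hermitian part of $L$ is $-H_{[1,n]}$, so that
$$Q\le\operatorname{Tr}e^{tL}\le2^ne^{-tE(n)}.\tag{2.4}$$

Colour the strips between the vertical lines alternately black and white. A bridge in a black strip *cuts* it, and a bridge in a white strip *links* the two neighbouring black strips. The loops are the boundaries of the black clusters. If there are $k$ such clusters, Euler's formula gives
$$N=2k+\#\text{links}-\#\text{cuts}+\text{const}.$$
Hence $\mathbb P$ is a continuum random-cluster measure with cluster weight $q=w^2\in[1,4]$, link intensity $w$ and cut intensity $1/w$. We use the following result.

**Theorem 2.4** ([DLM]). *Consider the continuum (or quantum) random-cluster model on $\mathbb Z\times\mathbb R$ with cluster weight $q\ge1$, link intensity $r_+$ and cut intensity $r_-$. If $r_+/r_-<q$, or if $r_+/r_-=q\le4$, then the free and wired infinite-volume measures coincide, and all clusters are almost surely bounded.*

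In our case $r_+/r_-=q$. Let $\phi$ be the resulting measure on bridges, under which all loops are bounded. A shift by one site exchanges the two colours, hence the free and wired measures. So $\phi$ is invariant under all translations. Distances below are in the supremum norm.

**Lemma 2.5.** *Fix $R$. Under $\mathbb P$, condition on the bridges at distance more than $K'$ from a point $z$. As $K'\to\infty$, the law of the bridges within distance $R$ of $z$ converges in total variation to their law under $\phi$. The convergence is uniform in the conditioning, and in all $n,t,z$ for which the box of radius $K'$ around $z$ fits in the cylinder.*

*Proof.* Order configurations by having more links and fewer cuts. Inside the box of radius $K'$, both the conditional law and $\phi$ lie between the free and wired measures of the box. In a monotone coupling, the probability of a discrepancy within distance $R$ is at most the difference between the wired and free expectations of $\#\text{links}-\#\text{cuts}$ in that window. Both counts are dominated by Poisson variables. The difference therefore converges to its infinite-volume value, which is $0$. ∎

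### 2.3 Proof of Proposition 2.3

By linearity, it suffices to treat a product $A$ of Pauli or identity matrices on the sites $0,\dots,m-1$. Let $z=(x,\tau)$. Suppose that the loops through the support of $A_x$ at time $\tau$ are contractible. Then inserting $A_x$ there multiplies the weight by a number $v(z)$ with $|v(z)|\le2^m$. Put $a=\phi[\operatorname{Re}v(z)]$, which does not depend on $z$.

**Step 1: cells.** Fix $\varepsilon>0$. Choose $R$ such that, with $\phi$-probability at least $1-2^{-m}\varepsilon$, these loops stay within distance $R-1$ of $z$. Choose $K'\ge R$ such that the error in Lemma 2.5 is at most $2^{-m}\varepsilon$, and then an integer $K\ge2^mK'/\varepsilon$.

Take $t\ge 2K$ to be a multiple of $K$. Tile the cylinder by cells of $K$ sites and duration $K$, ignoring fewer than $K$ leftover sites. Let $X$ be the set of $x$ such that $A_x$ is supported in one column of cells, and fix signs $(s_x)_{x\in X}$.

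Call $z=(x,\tau)$, with $x\in X$, *good* if it is at distance more than $K'+1$ from the boundary of its cell and the above loops stay within distance $R-1$ of $z$. Put $G(z)=s_x\operatorname{Re}v(z)$ if $z$ is good, and $G(z)=2^m$ otherwise. Write $\int_c$ for the sum over $x\in X$ and the integral over $\tau$ within the cell $c$. Then $\int_cG$ depends only on the bridges in $c$. By Lemma 2.5,
$$\mathbb E\Big[\int_cG\ \Big|\ \text{bridges outside }c\Big]\le K\sum_{x\in X\cap c}s_xa+C\varepsilon K^2,\tag{2.5}$$
where $C$ is an absolute constant.

**Step 2: expansion.** Let $M=\sum_{x\in X}s_xA_x$ and $Z=\operatorname{Tr}e^{-t(H_{[1,n]}-\lambda M)}$, with $0<\lambda\le1$. Using (2.3), expand $Z$ in bridges, insertions of $\lambda s_xA_x$, and insertions of the two boundary terms.

Relative to $w^{N(\beta)}$, the modulus of a trace gains a factor at most $2^n$ from the winding loops, $2^m$ from each $A_x$, and $2$ from each boundary insertion. The boundary insertions thus contribute at most $e^{2t}$ in total.

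If a cell contains a single insertion, at a good point $z$, then no other insertion touches its loops. It multiplies the term by $\lambda s_xv(z)$, whatever happens in the other cells. In each cell we sum this possibility together with that of having no insertion, and only then take absolute values. This yields
$$Z\le2^ne^{2t}\,Q\ \mathbb E\prod_cW_c,$$
where
$$W_c=\Big|1+\lambda\int_cs_xv\,\mathbf 1_{\rm good}\Big|+\lambda2^m\int_c\mathbf 1_{\rm not\ good}+\sum_{k\ge2}\frac{(\lambda2^mK^2)^k}{k!}.$$
Since $|1+y|\le1+\operatorname{Re}y+|y|^2/2$, we have $0\le W_c\le1+\lambda\int_cG+C_{K,m}\lambda^2$. Fix $\lambda$ so small that $C_{K,m}\lambda\le\varepsilon K^2$.

**Step 3: conclusion.** Apply (2.5) to the cells one after another, use (2.4), and let $t\to\infty$. The largest eigenvalue of $-H_{[1,n]}+\lambda M$ is then at most
$$-E(n)+2+\lambda\Big(\sum_{x\in X}s_xa+(C+1)\varepsilon n\Big).$$
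Given a state $\nu$, let $s_x$ be the sign of $\nu(A_x)-a$. We obtain
$$\sum_{x\in X}|\nu(A_x)-a|\le(C+1)\varepsilon n+\lambda^{-1}\big(\nu(H_{[1,n]})-E(n)+2\big).$$
At most $mn/K+K$ sites lie outside $X$, and $\varepsilon$ is arbitrary. So (2.2) holds with $\omega_0(A)=a$. The linear extension of $\omega_0$ is a limit of averages of translates of states, and hence a translation invariant state.

**The Potts chain.** Give the two end sites the full field, which changes $H_{[1,n]}$ by a bounded operator. In the expansion of the trace, the projections on equal spins are links, of intensity $1$, and the matrices $Y$ are cuts, of intensity $g/q$. A configuration with $k$ clusters has weight $q^k$. Thus $r_+/r_-=q/g$, and Theorem 2.4 and Lemma 2.5 apply.

Take for $A$ the Hermitian part of a product of clock and shift matrices, or of $i$ times such a product. These observables span the local algebra. Inserting such products leaves at most $q$ spin assignments on each cluster, each with a weight of modulus one. The trace therefore has modulus at most $q^k$. Steps 1–3 now apply with clusters in place of loops and with no boundary insertions. ∎

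## 3 Pure windows far from the centre

From now on we consider a reflection positive chain with a stable phase $\omega_0$. We subtract a constant from $h$ so that $E(n)/n\to0$, and we set $J=\|h\|$. Since $|E(m+n)-E(m)-E(n)|\le J$, Fekete's lemma gives $|E(n)|\le J$. Applying (2.2) to lowest eigenvectors, with $A=h_0$, identifies the energy of $\omega_0$. Thus
$$H_I\ge-J\ \text{ for every interval }I,\qquad\omega_0(h_x)=0.\tag{3.1}$$

### 3.1 The price of a boundary condition

**Lemma 3.1.** *Let $\omega$ be a ground state and let $\mathcal E$ be a unital completely positive map on $\mathfrak A_I$, extended by the identity outside $I$. Then*
$$\omega(H_{I^+})\le\omega\big(\mathcal E(H_{I^+})\big).$$
*In particular, $\omega(H_I)\le5J$ for every interval $I$.*

*Proof.* Write $\mathcal E(X)=\sum_iK_i^*XK_i$, with $K_i\in\mathfrak A_I$ and $\sum_iK_i^*K_i=1$. Then $\mathcal E(H_{I^+})-H_{I^+}=\sum_iK_i^*[H,K_i]$, and (1.1) applies.

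For the second claim, let $\mathcal E$ be the expectation in a lowest eigenvector of $H_I$. This gives $\omega(H_I)-2J\le E(|I|)+2J$. ∎

### 3.2 Existence of pure windows

For $I=[a,b]$, let
$$W_\ell(I)=[a-\ell,a+\ell]\cup[b-\ell,b+\ell].$$

**Lemma 3.2.** *Let $\omega$ be a ground state. For all $\ell,r\ge1$ and $\eta>0$, there is an interval $I\supset[-r,r]$ with $b-a>2\ell$ and $d_{W_\ell(I)}(\omega,\omega_0)\le\eta$.*

*Proof.* By Lemma 3.1, we may apply (2.2) to $\omega$ on the intervals $[-n,0]$. So there is $a<-r$ such that $d_V(\omega,\omega_0)\le\eta/2$, where $V=[a-\ell,a+\ell]$.

Let $\nu$ be either $\omega$ or $\omega_0$, and let $X\in\mathfrak A_V$ be positive definite. Consider the state $\nu(X\,\cdot\,)/\nu(X)$ on the sites to the right of $V$. For an interval $I'$ of such sites, the nonnegative operator $H_{I'}+J$ commutes with $X$. Hence
$$\nu\big(X(H_{I'}+J)\big)\le\|X\|\,\nu(H_{I'}+J)\le6J\|X\|.$$
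This state therefore has bounded energy, and (2.2) gives, for every local $Y$,
$$\frac1n\sum_{b=1}^n\big|\nu(XY_b)-\nu(X)\,\omega_0(Y)\big|\longrightarrow0 .$$
Use this for both choices of $\nu$, for finitely many $X$ spanning $\mathfrak A_V$, and for finitely many $Y$ spanning $\mathfrak A_{[-\ell,\ell]}$. We find arbitrarily large $b$ for which, on $W_\ell([a,b])$, each $\nu$ is within $\eta/4$ of $\nu|_V\otimes\omega_0|_{[b-\ell,b+\ell]}$. The claim follows. ∎

### 3.3 Erasing the defect

We now replace the state between two pure windows by $\omega_0$. The substitute for conditioning is the recovery map of Accardi–Cecchini [AC] and Petz [Pe]. Its use for rebuilding a state from its marginals is familiar in quantum information; see for instance [FR]. The point here is that the error in the energy must not grow with the length of $I$.

**Proposition 3.3.** *Let $\delta>0$. For every sufficiently large $\ell$, there is $\eta>0$ with the following property. If $\omega$ is a ground state, $I=[a,b]$ satisfies $b-a>2\ell$, and $d_{W_\ell(I)}(\omega,\omega_0)\le\eta$, then*
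$$\omega(H_{I^+})\le\delta .$$

*Proof.* In this proof, density matrices and the forms $\langle\cdot,\cdot\rangle_V$ refer to $\omega_0$. Constants $C$ depend only on $h$. Let $B=[a,a+\ell-1]\cup[b-\ell+1,b]$.

**Step 1: a martingale estimate.** Let $S$ be self-adjoint and supported at the site $a-1$, and let $V\subset[a,\infty)$ be finite. The functional $Y\mapsto\omega_0(SY)$ on $\mathfrak A_V$ has a density lying between $-\|S\|\rho_V$ and $\|S\|\rho_V$. So there is a self-adjoint $S^V\in\mathfrak A_V$, with $\|S^V\|\le\|S\|$, such that
$$\omega_0(SY)=\langle S^V,Y\rangle_V\qquad\text{for all }Y\in\mathfrak A_V.$$
Put $N(V)=\|S^V\|_V^2\le\|S\|^2$. If $V\subset V'$, then $\langle S^{V'},S^V\rangle_{V'}=\omega_0(SS^V)=N(V)$. Expanding the square and using (1.3), we get
$$\|S^{V'}-S^V\|_{V'}^2\le N(V')-N(V).$$
In particular, $N$ is nondecreasing. By translation invariance, $N_\ell:=N([a,a+\ell-1])$ does not depend on $a$, and it increases to a finite limit $N_\infty$. Therefore
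$$\|S^I-S^B\|_I^2\le N_\infty-N_\ell,\tag{3.2}$$
whatever the length of $I$.

**Step 2: the recovery map.** For $X\in\mathfrak A_I$, set
$$\mathcal R(X)=\rho_B^{-1/2}\operatorname{Tr}_{I\setminus B}\big(\rho_I^{1/2}X\rho_I^{1/2}\big)\rho_B^{-1/2}\in\mathfrak A_B,$$
with inverses taken on the support of $\rho_B$. This map is completely positive, and $\mathcal R(1)$ is the support projection of $\rho_B$. By construction,
$$\langle Y,\mathcal R(X)\rangle_B=\langle Y,X\rangle_I\qquad\text{for }Y\in\mathfrak A_B .$$
The choice $Y=1$ gives $\omega_0(\mathcal R(X))=\omega_0(X)$. The choice $Y=S^B$ gives $\omega_0(S\mathcal R(X))=\langle S^B,X\rangle_I$. By (3.2),
$$\big|\omega_0(S\mathcal R(X))-\omega_0(SX)\big|\le\|X\|\sqrt{N_\infty-N_\ell}.\tag{3.3}$$

Let $0<\xi<D^{-2\ell}$, and let $\Pi$ be the spectral projection of $\rho_B$ on $[\xi,1]$. Then $\omega_0(1-\Pi)\le\xi':=\xi D^{2\ell}$. Define the unital completely positive map
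$$\mathcal E(X)=\Pi\,\mathcal R(X)\,\Pi+\omega_0(X)(1-\Pi).$$
The difference $\mathcal E(X)-\mathcal R(X)$ is a sum of three terms, each with a factor $1-\Pi$ on the left or on the right. By the Cauchy–Schwarz inequality,
$$\big|\omega_0\big(S\mathcal E(X)\big)-\omega_0\big(S\mathcal R(X)\big)\big|\le3\|S\|\|X\|\sqrt{\xi'}.\tag{3.4}$$

**Step 3: the two boundary bonds.** The operator $h_{a-1}$ is a fixed finite sum of products $SX$, with $S$ as above and $X$ supported at $a$. The same holds symmetrically for $h_b$. Both $\mathcal E(h_{a-1})$ and $\mathcal E(h_b)$ are supported in $W_\ell(I)$ and have norm at most $J$. From (3.1), (3.3) and (3.4), we obtain
$$\omega\big(\mathcal E(h_{a-1}+h_b)\big)\le\epsilon_\ell+C\sqrt{\xi'}+2J\eta,\tag{3.5}$$
where $\epsilon_\ell\to0$ as $\ell\to\infty$.

**Step 4: the interior.** Let $P=H_I+J$. By (3.1), $P\ge0$ and $\omega_0(P)=J$. Since $\Pi$ commutes with $\rho_B$,
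$$\xi\,\|\Pi\mathcal R(P)\Pi\|\le\omega_0\big(\Pi\mathcal R(P)\Pi\big)\le\omega_0(\mathcal R(P))=J .$$
Thus $\|\mathcal E(P)\|\le J/\xi$ and $\omega_0(\mathcal E(P))\le J(1+\xi')$. Neither bound depends on $|I|$. As $\mathcal E(P)\in\mathfrak A_B$, it follows that
$$\omega\big(\mathcal E(H_I)\big)\le J\xi'+J\eta/\xi.\tag{3.6}$$

By Lemma 3.1, $\omega(H_{I^+})$ is at most the sum of the right-hand sides of (3.5) and (3.6). Choose $\ell$ large, then $\xi$ small, then $\eta$ small. ∎

## 4 Folding the chain into a ring

It remains to show that a deviation from $\omega_0$ always costs energy. In this section, the forms $\langle\cdot,\cdot\rangle_V$ refer to whichever state $\nu$ is under consideration. This may be a state on the chain or on a ring, and intervals of a ring are arcs.

### 4.1 Folded states

For an interval $I=[a,b]$ with at least two sites, define
$$j^+_\nu(I)=2\nu(u_b)-\sum_\alpha\|(T_\alpha)_b\|_I^2,\qquad j^-_\nu(I)=2\nu(u_a)-\sum_\alpha\|(\overline{T_\alpha})_a\|_I^2,$$
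$$F_\nu(I)=\nu(H_I)+\tfrac12\big(j_\nu^-(I)+j_\nu^+(I)\big).$$
These are continuous functions of $\rho_I$. The *mirror image* of a state on an interval is obtained by reversing the order of the sites and conjugating the density matrix. Part (b) below is a version of the inequality of Kennedy, Lieb and Shastry [KLS].

**Lemma 4.1.**

(a) *There is a state $\nu^I$ on the ring of $2|I|$ sites which equals $\nu|_I$ on one half and its mirror image on the other. The two bonds joining the halves have energies $j_\nu^\pm(I)$, and the total energy is $2F_\nu(I)$.*

(b) *If $I$ ends at $b$, and $I'$ is disjoint from $I$ and starts at $b+1$, then*
$$\nu(h_b)\ge\tfrac12\big(j^+_\nu(I)+j^-_\nu(I')\big).$$

(c) *$j^+_\nu(I)$ does not decrease when $I$ is extended to the left, and $j^-_\nu(I)$ does not decrease when $I$ is extended to the right.*

*Proof.* (a) In the product basis, let $\Psi=\sum_{i,j}(\rho_I^{1/2})_{ij}\,|i\rangle\otimes|j\rangle$, and place the second copy of $I$ in reverse order. Then
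$$\langle\Psi,(X\otimes\overline Y)\Psi\rangle=\operatorname{Tr}\big(\rho_I^{1/2}X\rho_I^{1/2}Y^*\big).$$
By (1.2), $h$ is invariant under conjugation combined with the exchange of its two sites. All the assertions follow.

(b) Let $X\in\mathfrak A_I$ and $Y\in\mathfrak A_{I'}$ be self-adjoint. Purify $\rho_{I\cup I'}$ with an auxiliary system $\mathsf a$, and take a Schmidt decomposition $\sum_i\sqrt{p_i}\,e_i\otimes f_i$ between $I$ and $I'\cup\mathsf a$. The Cauchy–Schwarz inequality and (1.3) give
$$\nu(XY)=\sum_{i,j}\sqrt{p_ip_j}\,\langle e_i,Xe_j\rangle\langle f_i,Yf_j\rangle\le\|X\|_I\|Y\|_{I'\cup\mathsf a}\le\tfrac12\big(\|X\|_I^2+\|Y\|_{I'}^2\big).$$
Apply this to each term $T_\alpha\otimes\overline{T_\alpha}$.

(c) This is (1.3). ∎

Let $H^{\rm ring}$ be the Hamiltonian of the ring of $2n$ sites, and denote its lowest eigenvalue by $2f(n)$. Since $|E(2n)|\le J$, we have $|f(n)|\le J$. The *excess* of a state $\nu$ on this ring is
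$$\operatorname{exc}(\nu)=\nu(H^{\rm ring})-2f(n)\ge0.$$
Lemma 4.1(a) gives
$$\operatorname{exc}(\nu^I)=2\big(F_\nu(I)-f(|I|)\big)\ge0.\tag{4.1}$$
If a ring is cut into two arcs $I$ and $I'$, Lemma 4.1(b) gives
$$\nu(H^{\rm ring})\ge F_\nu(I)+F_\nu(I').\tag{4.2}$$

### 4.2 States of vanishing excess

The next argument is in the spirit of the chessboard estimate [FILS].

**Proposition 4.2.** *Let $\nu_k$ be states on rings of even lengths $2n_k\to\infty$, with $\operatorname{exc}(\nu_k)\to0$. Then $\nu_k(A)\to\omega_0(A)$ for every local $A$, uniformly in the position at which $A$ is placed on the ring.*

*Proof.* Suppose not. Along a subsequence, there are then $\varepsilon>0$ and an arc of fixed length $\ell$ carrying a copy of $A$ with $|\nu_k(A)-\omega_0(A)|\ge\varepsilon$.

Let $I$ be the half ring that ends with this arc, and let $I'$ be the other half. By (4.1) and (4.2),
$$\operatorname{exc}(\nu_k^I)\le\operatorname{exc}(\nu_k^I)+\operatorname{exc}(\nu_k^{I'})\le2\operatorname{exc}(\nu_k).$$
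In $\nu_k^I$, the arc is followed by its mirror image. Repeat the operation with the doubled arc, $p$ times in all, where $2^p\ell\le n_k$. We obtain a state $\tilde\nu_k$ of excess at most $2^p\operatorname{exc}(\nu_k)$. It has an arc $\Lambda$ of length $2^p\ell$ whose consecutive blocks of length $\ell$ carry alternately the original state and its mirror image.

Let $p=p_k\to\infty$ so slowly that $2^p\ell\le n_k$ and $\operatorname{exc}(\tilde\nu_k)\le1$. Applying (3.1) to the complementary arc gives $\tilde\nu_k(H_\Lambda)\le1+5J$. Yet at a fraction at least $1/(2\ell)$ of the sites of $\Lambda$, the expectation of the translate of $A$ differs from $\omega_0(A)$ by at least $\varepsilon$. This contradicts (2.2). ∎

### 4.3 The pure phase can be folded at no cost

**Proposition 4.3.** *As $n\to\infty$, we have $f(n)\to0$ and $j^\pm_{\omega_0}([1,n])\to0$.*

*Proof.* Put $F_n=F_{\omega_0}([1,n])$. By (3.1),
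$$F_n=\tfrac12\big(j^-_{\omega_0}([1,n])+j^+_{\omega_0}([1,n])\big).$$
By Lemma 4.1(b) and (c), $F_n$ increases to a limit $F_\infty\le0$. By (4.1), $f(n)\le F_n$.

Let $\psi_n$ be a lowest eigenstate on the ring of $2n$ sites. Cut the ring into an arc of fixed length $m$ and its complement. By (4.1) and (4.2),
$$2f(n)\ge F_{\psi_n}([1,m])+f(2n-m).$$
By Proposition 4.2, the first term on the right tends to $F_m$. Let $f_*=\liminf f(n)$, which is finite, and let $n\to\infty$ along a sequence realizing it. We get $2f_*\ge F_m+f_*$. Since $m$ is arbitrary, $f_*\ge F_\infty$. Hence $f(n)\to F_\infty$.

By (4.1), the folded states $\omega_0^{[1,n]}$ now have excess tending to $0$. Apply Proposition 4.2 to the two bonds joining their halves. This gives $j^\pm_{\omega_0}([1,n])\to\omega_0(h_0)=0$, and therefore $F_\infty=0$. ∎

## 5 Proof of Theorem 2.2

Ground states exist, since every limit point of lowest eigenstates of $H_{[-n,n]}$ satisfies (1.1). Let $\omega$ be any ground state, and let $\delta>0$ and $r\ge1$.

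Choose $\ell$ so large that Proposition 3.3 applies and, by Proposition 4.3, that $j^\pm_{\omega_0}([1,\ell])\ge-\delta/2$. Choose $\eta$ as in Proposition 3.3. Decrease it if necessary, so that $j^\pm_\nu\ge-\delta$ for every state $\nu$ within distance $\eta$ of $\omega_0$ on an interval of $\ell$ sites.

Lemma 3.2 provides an interval $I=[a,b]\supset[-r,r]$ with $b-a>2\ell$ and $d_{W_\ell(I)}(\omega,\omega_0)\le\eta$. Apply Lemma 4.1(b) to the two bonds leaving $I$, and then Proposition 3.3. This gives
$$F_\omega(I)\le\omega(H_{I^+})-\tfrac12j^+_\omega([a-\ell,a-1])-\tfrac12j^-_\omega([b+1,b+\ell])\le2\delta .$$

Taking $\delta=1/k$ and $r=k$, we obtain intervals $I_k\supset[-k,k]$ with $F_\omega(I_k)\le2/k$. By (4.1) and Proposition 4.3,
$$0\le\operatorname{exc}(\omega^{I_k})\le4/k-2f(|I_k|)\longrightarrow0 .$$
Proposition 4.2 now shows that $\omega^{I_k}(A)\to\omega_0(A)$ for every local $A$. But $\omega^{I_k}$ coincides with $\omega$ on $I_k$. Hence $\omega=\omega_0$. ∎
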